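\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\HS}{\operatorname{\sf HS}}
\newcommand{\HK}{\operatorname{\sf HK}}
\newcommand{\Teich}{\operatorname{\sf Teich}}
\newcommand{\Per}{\operatorname{\sf Per}}
\newcommand{\Diff}{\operatorname{\sf Diff}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:} }
\newcommand{\pfstep}{\noindent{\bf Proof. Step 1:} }
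\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Teichm\"uller space for hypersymplectic structures\\[2mm]
and Donaldson's conjecture in families}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a closed 4-manifold. A hypersymplectic structure on $M$ is a triple
of closed 2-forms all of whose non-trivial linear combinations are symplectic.
Donaldson conjectured that such a triple can be deformed, with fixed cohomology
classes, to a hyperk\"ahler one, and a recent preprint of OpenAI proves this.
Building on that work, we show that the deformation is unique up to homotopy and
exists in arbitrary families: the inclusion of the hyperk\"ahler triples into
the hypersymplectic ones is a weak homotopy equivalence, with or without fixing
the periods. In particular, the hypersymplectic structures with given periods on
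a K3 surface have the weak homotopy type of the group of homologically trivial
diffeomorphisms. We deduce a global Torelli theorem: the Teichm\"uller space of
hypersymplectic structures is Hausdorff, and each of its components is
identified with a component of the space of positive 3-frames in $H^2(M,\R)$
orthogonal to no MBM class.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of results}

Let $M$ be a closed, connected, oriented 4-manifold. A triple
$\omega=(\omega_1,\omega_2,\omega_3)$ of closed 2-forms is {\bf hypersymplectic}
if $\omega_c:=\sum c_i\omega_i$ satisfies $\omega_c^2>0$ everywhere, for all
$c\in\R^3\setminus 0$. Such triples form an open subset $\HS$ in the Fr\'echet
space of triples of closed forms. We call $\omega\in\HS$ {\bf hyperk\"ahler} if
$\omega_i\wedge\omega_j=G_{ij}\mu$ for a volume form $\mu$ and a constant matrix
$G$. Equivalently, the $\omega_i$ are a basis of the parallel self-dual forms of
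a hyperk\"ahler metric. These triples form a subspace $\HK\subset\HS$. The group
$GL(3,\R)$ acts on both spaces.

By \cite{O}, $\HS$ is empty unless $M$ is a K3 surface or the torus
$\R^4/\Z^4$, and we assume that $M$ is one of these. For a K3 surface, let $\T$
be the group of diffeomorphisms acting trivially on $H^2(M)$. For the torus, let
$\T$ be the group of diffeomorphisms which fix the origin and act trivially on
$H^1(M)$. A {\bf root} is an integral class of square $-2$ on a K3 surface; up to
multiples, the roots are its MBM classes. By convention, the torus has no roots.

The {\bf period domain} $\D\subset H^2(M,\R)^3$ consists of the triples which
span a positive 3-space orthogonal to no root. The {\bf period map}
$\Per(\omega)=([\omega_1],[\omega_2],[\omega_3])$ takes $\HS$ to $\D$
(Section~\ref{sec-cone}). We write $\HS_a$ and $\HK_a$ for its fibers over
$a\in\D$. The {\bf Teichm\"uller space of hypersymplectic structures}
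$\Teich_{hs}$ is the quotient of $\HS$ in which two triples are identified if
they are joined by a path with constant periods. For a single symplectic form,
the same recipe gives the usual symplectic Teichm\"uller space, by Moser's
theorem.

\begin{theorem}\label{main}
Let $M$ be a K3 surface or a 4-torus.
\begin{description}
\item[(a)] The map $\Per:\HS\to\D$ is a Serre fibration.
\item[(b)] The inclusions $\HK\subset\HS$ and $\HK_a\subset\HS_a$, $a\in\D$, are
weak homotopy equivalences. For $\omega\in\HK_a$, so is the orbit map
\[ \T\longrightarrow\HS_a,\qquad \varphi\mapsto\varphi^*\omega. \]
\item[(c)] The natural map $\HK/\Diff_0\to\Teich_{hs}$ is bijective. The space
$\Teich_{hs}$ is a Hausdorff manifold, and the period map takes each of its
components homeomorphically onto a component of $\D$.
\end{description}
\end{theorem}

\pf See Theorems \ref{serre}, \ref{equiv} and \ref{teich}. \done

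The plan is to show that the homotopy type of $\HS_a$ does not depend on $a$,
and to compute it at the periods of a Kummer surface. There every triple has
sixteen canonical pseudoholomorphic spheres. Contracting them and passing to a
double cover gives a torus with a canonical Lagrangian fibration. Once this
fibration is fixed, the problem is convex, and averaging solves it.

\subsection{The space of hypersymplectic structures}

Amerik and Verbitsky \cite{AV} described the Teichm\"uller spaces of
hyperk\"ahler structures and of symplectic forms of K\"ahler type. They asked
whether Hausdorffness survives when one admits all symplectic deformations of
such a form \cite[Question 1.4]{AV}. Behind this question is the conjecture that
every symplectic form on a K3 surface is K\"ahler. Donaldson \cite{D2} proposed
hypersymplectic triples as an approach to this conjecture. His conjecture on
triples, as formulated in \cite{FY}, says that
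$\pi_0(\HK_a)\to\pi_0(\HS_a)$ is onto. It was proved for triples with a circle
symmetry by Fine, He and Yao \cite{FHY}, and in general in \cite{O}.

The path built in \cite{O} depends on a generic perturbation, a nodal torus
fibration and a gluing construction. It does not tell us whether the
hyperk\"ahler structure at its end is determined, up to isotopy, by the initial
triple. This is a real issue, because $\HK_a$ can be disconnected: for the torus
it has infinitely many components, by the work of Lou and Zhang \cite{LZ}.
Theorem~\ref{main} gives this uniqueness, together with its analogues for all
homotopy groups. Here are two consequences.

\begin{corollary}\label{bundles}
Let $X\to B$ be a bundle of K3 surfaces or 4-tori over a CW complex, with a
continuous fiberwise hypersymplectic structure which is hyperk\"ahler over a
subcomplex $A$. It can be deformed, relative to $A$ and without changing the
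periods of any fiber, to a fiberwise hyperk\"ahler structure. If the structure
group is $\T$, then $X$ is the pullback of the universal hyperk\"ahler family
under the period map $B\to\D$. In particular, $X$ is trivial if this map is
null-homotopic.
\end{corollary}

\pf Over a cell the bundle is trivial, and $\HK\subset\HS$ is a map of Serre
fibrations over $\D$ which is a weak equivalence on the fibers. So the
deformation can be constructed cell by cell. The remaining claims hold because
$\HK\to\D$ is a principal $\T$-bundle (Theorem~\ref{torelli}). \done

Such families occur in $G_2$-geometry: a coassociative fibration of a closed
$G_2$-structure over a framed base has hypersymplectic fibers \cite{D3}.

\begin{corollary}\label{positive}
Let $\omega\in\HK$, and let $\varphi\in\T$ satisfy
$\omega_c\wedge\varphi^*\omega_c\geq0$ for all $c\in\R^3$. Then $\varphi$ is
isotopic to the identity. Any family of such diffeomorphisms over a CW complex
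is null-homotopic in $\T$.
\end{corollary}

\pf The triples $(1-t)\omega+t\varphi^*\omega$ are hypersymplectic. So the family
becomes null-homotopic in $\HS_a$, and Theorem~\ref{main}(b) applies. \done

No bound on the displacement or on the dilatation of $\varphi$ is assumed here.
Corollary~\ref{symp} is a version for symplectomorphisms.

Two results of the preprint \cite{O} are used without proof; they are stated in
Theorem~\ref{input}. From \cite{O} we also take the idea of deforming two of the
forms and recovering the third one by convexity. The use of pseudoholomorphic
torus fibrations for this problem was proposed by Li \cite{Li} and carried out
in \cite{O}. Linear deformations in the presence of symmetry appear in
\cite{FHY}. Reducing a Torelli theorem to Kummer surfaces goes back to
\cite{PS}.

We answer the question of \cite{AV} for triples only. Whether the symplectic
Teichm\"uller space of a K3 surface is Hausdorff is not decided here. The
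following intermediate problem, on the symplectic couples of Geiges \cite{Ge},
is also left open.

\begin{question}
Let $\omega_2,\omega_3$ be closed forms on a K3 surface, all of whose
non-trivial linear combinations are symplectic. Do they belong to a
hypersymplectic triple?
\end{question}

\section{Hypersymplectic manifolds: basic facts}

\subsection{Definite pairs}

\begin{definition}
A {\bf definite pair} is a closed complex 2-form $\Omega=\omega_2+i\omega_3$ such
that all non-trivial real combinations of $\omega_2,\omega_3$ have positive
square.
\end{definition}

For such a pair there are unique functions $x$ and $y>0$ for which
\begin{equation}\label{flat}
\Omega^\flat:=\omega_2+i\,\frac{\omega_3-x\omega_2}{y}
\end{equation}
has square zero. The form $\Omega^\flat$ need not be closed. It is of type
$(2,0)$ for a unique almost complex structure $J=J_\Omega$, and $c_1(J)=0$. This
construction is pointwise. We use two facts of linear algebra (see \cite{D2}, or
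\cite[Section 2]{O}).
\begin{itemize}
\item A real tangent 2-plane is a complex line if and only if $\Omega$ vanishes
on it.
\item For a closed form $\eta$, the triple $(\eta,\omega_2,\omega_3)$ is
hypersymplectic if and only if $\eta$ or $-\eta$ {\bf tames} $J$, that is, is
positive on all complex lines.
\end{itemize}

\begin{definition}
The {\bf taming cone} $K(\Omega)\subset H^2(M,\R)$ is the set of classes of closed
forms taming $J_\Omega$. The pair is {\bf tame} if $K(\Omega)\neq\emptyset$. It is
{\bf integrable} if $x$ and $y$ are constant. In that case $\Omega^\flat$ is
closed, so that it is a holomorphic symplectic form.
\end{definition}

\begin{definition}
A {\bf family} of pairs, or of triples, is a smooth fiber bundle $X\to B$ over a
compact manifold, with a pair or a triple on each fiber, depending smoothly on
the point of $X$. It has {\bf constant periods} if the cohomology classes of the
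forms are locally constant on $B$. A {\bf deformation} of such a family is a
family with constant periods on $X\times[0,1]\to B\times[0,1]$ which restricts to
the given one at $0$.
\end{definition}

\subsection{Torelli theorem and the taming cone}\label{sec-cone}

The Grassmannian of positive 3-spaces in $H^2(M,\R)$ is contractible. The
3-spaces orthogonal to a root form a locally finite union of closed submanifolds
of codimension 3. Hence $\D$ is open, and $\D/GL(3,\R)$ is connected and simply
connected.

\begin{theorem}\label{torelli}
(Torelli theorem; see \cite[Chapter 12.K]{Be}, \cite{Hu}.) The period map
$\HK\to\D$ is a principal $\T$-bundle.
\end{theorem}

We recall how this follows from the usual formulation. On a torus, the Albanese
map of the flat metric is the unique element of $\T$ taking a hyperk\"ahler
triple to a constant one. On a K3 surface, the period map is onto $\D$ and has
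local sections, by the surjectivity of the period map, the local Torelli theorem
and Yau's theorem. Two hyperk\"ahler triples with the same periods are related,
up to sign, by a diffeomorphism acting on $H^2$ as $\pm1$, and $-1$ is excluded
by \cite{D1}. An automorphism acting trivially on $H^2$ is the identity. So
$\HK_a$ is a free orbit of $\T$. The diffeomorphism relating two triples depends
continuously on them, since isometries between convergent sequences of metrics
have smoothly convergent subsequences.

For a tame pair with classes $a_2,a_3$, put
$V:=\langle a_2,a_3\rangle^\perp\subset H^2(M,\R)$. This space is Lorentzian, and
contains the class of every closed $J$-holomorphic curve. The cone $K(\Omega)$ is
convex and invariant under translations by $\langle a_2,a_3\rangle$. We call
{\bf forward} the component of $\{c\in V\mid c^2>0\}$ which contains
$K(\Omega)\cap V$.

\begin{theorem}\label{input}
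(\cite{O}: Theorem 1.1, Corollary 1.3, and the taming criterion stated in
Section 1.2.)
\begin{description}
\item[(i)] Every hypersymplectic triple on a closed connected 4-manifold is
joined to a hyperk\"ahler triple by a smooth path of hypersymplectic triples
with constant periods. The manifold is a K3 surface or a torus.
\item[(ii)] Let $\Omega$ be a tame pair. A forward class $c\in V$ which is positive
on every irreducible closed $J_\Omega$-holomorphic curve belongs to $K(\Omega)$.
\end{description}
\end{theorem}

By (i) and Theorem~\ref{torelli}, $\Per(\HS)=\D$. Given $a_2,a_3$, we call the
components of $\{c\mid (c,a_2,a_3)\in\D\}$ {\bf chambers}. Modulo
$\langle a_2,a_3\rangle$, they are the convex pieces into which the roots lying in
$V$ cut the two halves of the positive cone of $V$.

We use freely Gromov compactness, positivity of intersections and the adjunction
formula \cite{MS}. Since $c_1=0$, an irreducible curve $C$ of geometric genus $g$
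has $C^2\geq 2g-2$, with equality exactly when $C$ is embedded. For a tame pair on
a torus we have $g\geq1$, because $\pi_2=0$.

\begin{lemma}\label{chamber}
The taming cone of a tame pair is a chamber. It is locally constant in families
of tame pairs with constant periods.
\end{lemma}

\pf Since $\Per(\HS)=\D$, the convex set $K(\Omega)$ lies in a chamber $K'$. An
irreducible curve $C$ is positive on $K(\Omega)$. If $C^2\geq0$, its class is a
non-zero vector in the closure of the forward cone, so it is positive on $K'$.
Otherwise its class is a root, which has constant sign on $K'$. By
Theorem~\ref{input}(ii), $K(\Omega)=K'$. Taming is an open condition, so the
taming cones of nearby pairs meet, and therefore coincide. \done

\begin{lemma}\label{select}
Let $\Omega_b$, $b\in B$, be a family of tame pairs, and let
$c(b)\in K(\Omega_b)$ depend smoothly on $b$. Then there is a smooth family of
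taming forms $\eta_b$ with $[\eta_b]=c(b)$. If $B=B_0\times[0,1]$, these forms can
be prescribed over one or both ends. The same holds with continuous instead of
smooth dependence on $b$.
\end{lemma}

\pf Work in a local trivialization, and let $h(c)$ be the harmonic representative
of $c$ for a fixed metric. If $\eta$ is a solution at $b_0$, then
$\eta+h(c(b)-c(b_0))$ is a solution near $b_0$. Prescribed forms extend to a
neighbourhood of the ends in the same way. The taming forms in a given class are
a convex set, so local solutions can be patched by a partition of unity on $B$.
\done

\subsection{Holomorphic curves}

Curves in a holomorphic symplectic surface have unobstructed deformations. The
next lemma extends this to definite pairs; it is a form of automatic
transversality (compare \cite{HLS}).

\begin{lemma}\label{defo}
Let $\Omega_b$ be a family of definite pairs on $M$, and $C$ a connected embedded
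closed curve, holomorphic at $b=b_0$. Suppose that $\int_C\Omega_b=0$ for all $b$.
Then the pairs $(b,C')$ close to $(b_0,C)$, with $C'$ holomorphic at $b$, form a
manifold. It submerses onto a neighbourhood of $b_0$, with fibers of dimension
$b_1(C)$. If $C$ is a torus, the normal field of a non-zero tangent vector to
the fiber vanishes nowhere.
\end{lemma}

\pf Nearby curves are given by normal fields $v$ solving $(\exp v)^*\Omega_b=0$.
The left side takes values in the complex 2-forms on $C$ of integral zero. Its
linearization in $v$ at $(b_0,0)$ is $d(\iota_v\Omega|_C)$, where
$\Omega=\Omega_{b_0}$. The map $v\mapsto\alpha:=\iota_v\omega_2|_C$ identifies the
normal bundle with $T^*C$. The form $\iota_v\Omega^\flat|_C$ has type $(1,0)$, so
it equals $\alpha+i*\alpha$. By \eqref{flat}, the linearization is the elliptic
operator
\[ D\alpha=\big(d\alpha,\ d(x\alpha+y*\alpha)\big). \]
Consider the operator $Pu=d(x\,du+y*du)$ on functions. It is elliptic of index
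zero and has no term of order zero. By the maximum principle its kernel consists
of the constants, so its image consists of all 2-forms of integral zero. Since
$D(\alpha+du)=D\alpha+(0,Pu)$, the operator $D$ is onto the pairs of forms of
integral zero, and $\alpha\mapsto[\alpha]$ identifies $\ker D$ with $H^1(C,\R)$.
The implicit function theorem in H\"older spaces and elliptic regularity give
the claims about the manifold.

If $D\alpha=0$, then $y\,d{*\alpha}=-dx\wedge\alpha-dy\wedge*\alpha$. Thus the
$(1,0)$-form $\sigma=\alpha+i*\alpha$ satisfies
$|\bar\partial\sigma|\leq{\rm const}\,|\sigma|$. By the similarity principle, a
non-zero such $\sigma$ has only isolated zeros, of positive index. On a torus it
can have none. \done

\section{Families of tame pairs on a torus}

\begin{proposition}\label{fibration}
Let $\Omega$ be a tame pair on a 4-torus $Y$. Let $F\in V$ be a primitive integral
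class with $F^2=0$, with the sign chosen so that it is positive on $K(\Omega)$.
Then the holomorphic curves of class $F$ are the fibers of a smooth torus bundle
$\pi:Y\to\Sigma$. In a family with constant periods, $\pi$ depends smoothly on the
parameter.
\end{proposition}

\pf Suppose that $F=\sum m_j[C_j]$, with $C_j$ irreducible curves and $m_j$
positive integers. The $[C_j]$ lie in the closed forward cone, in which $F$ spans
an extremal ray. As $F$ is primitive, there is a single curve, of multiplicity
one. By adjunction it is an embedded torus. Two distinct curves of class $F$ are
disjoint, because $F^2=0$.

Now take a family of tame pairs on $Y$ with constant periods, over a closed ball
or an interval $B$. Let $\mathcal M$ be the space of all $(b,C)$ with $C$ a curve
of class $F$, holomorphic at $b$. These curves cannot degenerate, so $\mathcal M$
is compact. By Lemma~\ref{defo} it is a manifold, submersing to $B$ with
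2-dimensional fibers, and the evaluation map from the universal curve over
$\mathcal M$ to $B\times Y$ is a local diffeomorphism. This map is injective and
has closed image. It is therefore a diffeomorphism, provided that $\mathcal M$ is
non-empty.

To find a curve, complete $\Omega$ to a triple, and apply what was just proved to
the path of Theorem~\ref{input}(i). At the end of this path the pair is
translation invariant. Being primitive and isotropic, $F$ is the class of a real
subtorus. The pair vanishes on this subtorus, since $F\in V$. So the subtorus is
holomorphic, and curves of class $F$ exist along the whole path. \done

For fixed $\omega_2$, the condition that $\omega_2+i\omega_3$ be definite is not
convex in $\omega_3$: at a point, the set of solutions is homotopy equivalent to
a circle. A common Lagrangian plane removes this difficulty.

\begin{lemma}\label{convex}
Let $\omega_2$ be a 2-form on $\R^4$ with $\omega_2^2>0$, and $L$ a Lagrangian
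plane. The forms $\omega_3$ such that $\omega_3|_L=0$ and $\omega_2+i\omega_3$ is
definite make up two disjoint convex cones, open among the forms vanishing on
$L$.
\end{lemma}

\pf Let $\ell$ be a 2-form with kernel $L$. It is isotropic for the wedge product,
and the forms vanishing on $L$ make up $\ell^\perp$. The quotient $\ell^\perp/\ell$
has signature $(2,2)$, and the orthogonal complement of $\omega_2$ in it has
signature $(1,2)$. The pair is definite exactly when the projection of $\omega_3$
to this Lorentzian space has positive square. \done

Call a pair on a 4-torus {\bf flat} if it is invariant under a simply transitive
torus action. Flat pairs are integrable.

\begin{theorem}\label{torus}
Let $\Omega_b$ be a family of tame pairs with constant periods on 4-tori $Y_b$.
Suppose that there is a locally constant primitive class $F\in H^2(Y_b,\Z)$ with
$F^2=0$ and $F\cdot[\Omega_b]=0$. Then the family can be deformed, through tame
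pairs, to a family of flat pairs, whose torus actions depend smoothly on $b$.
\end{theorem}

\pfstep Consider first one fiber $Y$, with the fibration $\pi:Y\to\Sigma$ of
Proposition~\ref{fibration}. The homotopy exact sequence shows that $\Sigma$ is a
2-torus, and that the first homology $\Lambda$ of a fiber of $\pi$ embeds in
$H_1(Y,\Z)$. In particular $\Lambda$ has no monodromy over $\Sigma$.

The fibers of $\pi$ are Lagrangian for $\omega_2$. By the action-angle theorem
\cite{Du}, they are the orbits of a canonical free action of
$T=(\Lambda\otimes\R)/\Lambda$ preserving $\omega_2$. Let $v_1,v_2$ be the vector
fields given by a basis of $\Lambda$. The forms $\rho_j=-\iota_{v_j}\omega_2$ are
the pullbacks of a closed coframe on $\Sigma$.

Choose classes in $H^1(Y,\R)$ restricting to the dual basis of $\Lambda$. By
averaging, represent them by closed $T$-invariant forms $\theta_1,\theta_2$. The
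functions $\theta_j(v_k)$ are constant, hence equal to $\delta_{jk}$. It follows
that
\begin{equation}\label{normal}
\omega_2=\rho_1\wedge\theta_1+\rho_2\wedge\theta_2+h\,\rho_1\wedge\rho_2
\end{equation}
for a function $h$ on $\Sigma$. Replacing $\theta_j$ by $\theta_j+du_j$, with
$u_j\in C^\infty(\Sigma)$, changes the last term by $d(u_1\rho_1+u_2\rho_2)$. This
is an arbitrary exact 2-form on $\Sigma$, so we can make $h$ constant.

\step2 The forms $\rho_j,\theta_j$ define a linear map $\lambda$ which assigns a
closed representative to each class in $H^1(Y,\R)$. It has three properties: its
values are $T$-invariant, $\lambda[\rho_j]=\rho_j$, and the induced map on
$H^2=\bigwedge^2H^1$ sends $[\omega_2]$ to $\omega_2$. These properties do not
depend on a basis of $\Lambda$. Given the second one, the third is an affine
condition on $\lambda$, since \eqref{normal} has no term $\theta_1\wedge\theta_2$.
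So the maps $\lambda$ with these properties form a non-empty affine space.

Locally on $B$, Step 1 can be carried out smoothly in $b$. A partition of unity
on $B$ now gives a global smooth family $\lambda_b$. Each $\lambda_b$ yields a
closed coframe $\rho_1,\rho_2,\theta_1,\theta_2$ on $Y_b$. The dual vector fields
commute and generate a simply transitive action of a 4-torus $G_b$. This action
preserves $\omega_2$ and permutes the fibers of $\pi$.

\step3 Let $\bar\omega_3$ be the average of $\omega_3$ over $G_b$, and put
\[ \Omega_{b,t}=\omega_2+i\big((1-t)\omega_3+t\bar\omega_3\big). \]
Each translate $g^*\omega_3$ vanishes on the fibers of $\pi$ and makes a definite
pair with $\omega_2=g^*\omega_2$. As $G_b$ is connected, at each point all these
translates lie in the same cone of Lemma~\ref{convex}. So $\Omega_{b,t}$ is a
definite pair. Its class does not depend on $t$, and it is flat for $t=1$.

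Tameness follows by the argument of Thurston and Gompf \cite{Go}. The fibers of
$\pi$ are holomorphic for $\Omega_{b,t}$. With suitable signs,
$\pm\theta_1\wedge\theta_2$ is positive on the vertical complex lines, while
$\pm\rho_1\wedge\rho_2$ vanishes on them and is positive on all other complex
lines. The bundle of complex lines is compact, so the closed form
$\pm\theta_1\wedge\theta_2\pm N\rho_1\wedge\rho_2$ is taming for large $N$. \done

\begin{remark}\label{equivariant}
Suppose that the pairs are invariant under a fiberwise involution $\tau$ acting
as $-1$ on $H^1$. Then $\tau$ preserves $F$, permutes the fibers of $\pi$, and
changes the signs of $v_j$ and $\rho_j$. So $\lambda\mapsto-\tau^*\lambda$ is an
involution of the affine space of Step 2. We can choose the local families
$\lambda_b$ in its fixed locus, which is again a non-empty affine space. The
deformation is then $\tau$-invariant.

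This construction also works when only the orbifolds $Y_b/\tau$ form a bundle
over $B$, the tori being defined locally on $B$ and uniquely up to $\tau$. Indeed,
the fixed locus depends only on the orbifold and its pair, so the partition of
unity argument is unchanged.
\end{remark}

\section{Families of tame pairs on a K3 surface}

\subsection{Local modifications}

We need the following standard cut-off. Let $Z$ be a compact submanifold, $r$ the
distance to $Z$, and $\gamma$ a closed 2-form near $Z$ whose pullback to $Z$
vanishes. The radial homotopy formula gives a primitive $\beta$ of $\gamma$,
linear in $\gamma$, with $|\beta|\leq Cr$. Since $\int_0 dr/r$ diverges, for any
$\varepsilon>0$ there is a function $\chi(r)\in[0,1]$ which equals $1$ near $0$,
vanishes for $r\geq\varepsilon$, and satisfies $Cr|\chi'|\leq\varepsilon$. Then
\begin{equation}\label{cutoff}
d(\chi\beta)=\gamma\ \text{ near }Z,\qquad
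|d(\chi\beta)-\chi\gamma|\leq\varepsilon\ \text{ everywhere}.
\end{equation}
This can be done smoothly in compact families, and equivariantly for an
involution.

\begin{lemma}\label{straighten}
Let $\Omega$ be a tame pair, and $Z$ a finite set or an embedded closed
holomorphic curve. Let $\Theta$ be a closed complex 2-form near $Z$ which equals
$\Omega^\flat$ at the points of $Z$. Apply \eqref{cutoff} to
$\gamma=\Theta-\Omega$. For small $\varepsilon$, all the forms
$\Omega+t\,d(\chi\beta)$, $t\in[0,1]$, are tame pairs, and the last of them equals
$\Theta$ near $Z$. One $\varepsilon$ can be used for a whole compact family.
\end{lemma}

\pf Both $\Omega$ and $\Theta$ pull back to zero on $Z$, so \eqref{cutoff} applies.
On the support of $\chi$ we have $\Theta=\Omega^\flat+O(\varepsilon)$. Hence
\[ \Omega+t\,d(\chi\beta)=(1-t\chi)\Omega+t\chi\,\Omega^\flat+O(\varepsilon) \]
in the uniform norm. By \eqref{flat}, the forms $(1-s)\Omega+s\Omega^\flat$,
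$s\in[0,1]$, are pointwise definite and all define the same structure $J_\Omega$.
By compactness, the modified pair is definite, and its almost complex structure
is $O(\varepsilon)$-close to $J_\Omega$. A fixed form taming $J_\Omega$ tames it as
well. \done

Recall that $T^*\C P^1$ is the minimal resolution of $\C^2/{\pm1}$, and that its
canonical holomorphic 2-form corresponds to a constant multiple of
$dz_1\wedge dz_2$.

\begin{lemma}\label{resolve}
Let $Y$ be a closed 4-manifold with an involution $\tau$ and an invariant definite
pair $\Omega$. Suppose that each fixed point has a chart in which $\tau=-1$ and
$\Omega=dz_1\wedge dz_2$. Let $X$ be the minimal resolution of $Y/\tau$, and
$\widehat\Omega$ the induced pair on $X$. Then $\Omega$ is tame if and only if
$\widehat\Omega$ is tame.
\end{lemma}

\pf Let $\eta$ be a closed taming form on $Y$, which we may assume invariant. Let
$\kappa$ be the constant K\"ahler form given by the $(1,1)$-part of $\eta$ at a
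fixed point. Apply \eqref{cutoff} to $\gamma=\kappa-\eta$. The form
$\eta+d(\chi\beta)$ is $\varepsilon$-close to $(1-\chi)\eta+\chi\kappa$, so it is
taming. We may therefore assume that $\eta=dd^c|z|^2$ near each fixed point, for
some Hermitian norm. For $s>0$, the potential $\sqrt{|z|^4+s^2}+s\log|z|^2$
defines a K\"ahler form on the resolution. As $s\to0$ it converges smoothly to
$|z|^2$ away from the origin. Patching the two potentials on a fixed annulus
gives a taming form on $X$.

Conversely, let $\eta$ be a closed taming form on $X$. Let $S$ be an exceptional
curve, and $p:T^*S\to S$ the projection. The function $|z|^4$ is the squared norm
on the fibers of $p$, so $\kappa=p^*(\eta|_S)+dd^c|z|^4$ is K\"ahler near $S$. It has
the same pullback to $S$ as $\eta$. Using \eqref{cutoff} as before, we may assume
that $\eta=\kappa$ near $S$. On a punctured ball in $\C^2$ this form is $dd^cu$,
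where
\[ u=A\log|z|^2+f\circ p+|z|^4,\qquad A>0,\quad f\in C^\infty(S). \]
Since $u\to-\infty$ at the origin, for large $N$ the regularized maximum of $u$ and
$|z|^2-N$ is smooth and strictly plurisubharmonic on the ball, and equals $u$
near its boundary. This gives a taming form on $Y$. \done

\subsection{Kummer periods}

Let $E$ be an elliptic curve. Identify the K3 manifold $M$ with the Kummer
surface of $E\times E$. Let $a_2+ia_3$ be the class of a holomorphic symplectic
form, $a_1$ a K\"ahler class, and $\delta_1,\dots,\delta_{16}$ the classes of the
exceptional curves. The sum $\sum\delta_j$ is divisible by 2. The class $F_0$ of a
fiber of $M\to E/{\pm1}$ is isotropic and orthogonal to $a_2$, $a_3$ and all the
$\delta_j$.

\begin{theorem}\label{kummer}
Let $X\to B$ be a K3 bundle with structure group $\T$. Let $\Omega_b$ be a family
of tame pairs on it, with $[\Omega_b]=a_2+ia_3$ and $a_1\in\pm K(\Omega_b)$. Then
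this family can be deformed, through tame pairs, to a family of integrable
pairs.
\end{theorem}

\pfstep We find sixteen spheres in each fiber. Put
$c_j=a_1+\frac12(a_1\cdot\delta_j)\delta_j\in V$. On the Kummer surface, $c_j$ has
positive square, vanishes on $\delta_j$, and is positive on all other irreducible
curves. Every root in $V$ is effective there, up to sign. So $\pm\delta_j$ are the
only roots in $V$ orthogonal to $c_j$, and $c_j$ lies on the boundary of the
chamber of $a_1$.

Assume that $a_1\in K(\Omega_b)$; in the other case, change the signs of $a_1$,
$c_j$ and $\delta_j$. By Lemma~\ref{chamber}, $c_j$ lies in the closure of
$K(\Omega_b)$ but not in $K(\Omega_b)$. Theorem~\ref{input}(ii) gives an
irreducible curve $C$ with $c_j\cdot C\leq0$. As $C$ is positive on $K(\Omega_b)$,
we have $c_j\cdot C=0$. Since $V$ is Lorentzian, $C^2<0$. By adjunction, $C$ is an
embedded sphere and its class is a root, which must be $\delta_j$. Denote this
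sphere by $S_{j,b}$.

By positivity of intersections, $S_{j,b}$ is the only irreducible curve in its
class, and the sixteen spheres are disjoint. By uniqueness and Lemma~\ref{defo},
they depend smoothly on $b$.

\step2 We make the pairs holomorphic near the spheres. Let $S=S_{j,b}$. Using a
smooth family of Hermitian metrics, let $N$ be the orthogonal complement of $TS$.
It is a complex line bundle, and $v\mapsto\iota_v\Omega_b^\flat|_S$ identifies it
with the holomorphic cotangent bundle of the Riemann surface $S$. The exponential
map then identifies a neighbourhood of $S$ with a neighbourhood of the zero
section in $T^*S$. Let $\Theta$ be the canonical holomorphic 2-form of $T^*S$,
transported to $X_b$. At the points of $S$, both $\Theta$ and $\Omega_b^\flat$
vanish on $TS$ and on $N$, and they pair these two planes in the same way. So
they are equal there.

By Lemma~\ref{straighten}, after a deformation through tame pairs we may assume
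that $\Omega_b=\Theta$ near each $S_{j,b}$.

\step3 We pass to a torus. Contracting the spheres gives a smooth bundle of
orbifolds over $B$. Near each singular point there is a chart $\C^2/{\pm1}$ in
which $\Omega_b=dz_1\wedge dz_2$. This chart comes from a uniformization of
$S_{j,b}$, so it is well defined up to a linear map.

Since $\sum\delta_j$ is even and $H^1(M,\Z/2)=0$, the complement of the spheres has
a unique double cover which is non-trivial around each of them. Adding sixteen
points, we obtain a closed connected manifold $Y_b$ with an involution $\tau$. These
manifolds form a bundle locally on $B$, uniquely up to $\tau$. The induced pair on
$Y_b$, still denoted $\Omega_b$, is tame by Lemma~\ref{resolve}. The Euler
characteristic of $Y_b$ is $2(24-32)+16=0$. By Theorem~\ref{input}(i), $Y_b$ is a
torus.

As $b_1(Y_b/\tau)=0$, the involution acts as $-1$ on $H^1(Y_b)$, hence trivially on
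$H^2(Y_b)$. Thus $H^2(Y_b,\Q)$ is identified with
$\langle\delta_1,\dots,\delta_{16}\rangle^\perp\subset H^2(M,\Q)$, with the
intersection form doubled. A rational multiple of $F_0$ is a locally constant
primitive isotropic class orthogonal to $[\Omega_b]$.

Theorem~\ref{torus} and Remark~\ref{equivariant} now give a deformation
$\Omega_{b,t}$ through $\tau$-invariant tame pairs, defined globally on the bundle
of orbifolds, with $\Omega_{b,1}$ flat. Since $[\Omega_{b,1}]^2=0$, we have
$\Omega_{b,1}^2=0$ pointwise, that is, $\Omega_{b,1}=\Omega_{b,1}^\flat$.

\step4 We make this deformation holomorphic near the fixed points. At a fixed
point $q\in Y_b$ we have two charts: the one of Step 3, and the one given by the
torus action preserving $\Omega_{b,1}$. Regard them as maps $k_0,k_1$ to $T_qY_b$
whose derivative at $q$ is the identity; this removes their linear ambiguity.
Then $k_t=(1-t)k_0+tk_1$ is a chart near $q$ with $k_t\circ\tau=-k_t$. Consider the
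value of $\Omega_{b,t}^\flat$ at $q$ as a constant form on $T_qY_b$, and put
\[ \Theta_{b,t}=k_t^*\big(\Omega^\flat_{b,t}(q)\big). \]
For $t=0$ and $t=1$, this form equals $\Omega_{b,t}$ on a neighbourhood of $q$ of
uniform size.

Apply Lemma~\ref{straighten} equivariantly, with parameter space
$B\times[0,1]$. For small $\varepsilon$ the correction $d(\chi\beta)$ vanishes at
$t=0,1$. We get a deformation through invariant tame pairs with the same ends,
and which equals $\Theta_{b,t}$ near each fixed point.

\step5 Resolve the singularities of $Y_b/\tau$ in the charts $k_t$, using the
complex structure on $T_qY_b$ defined by $\Omega^\flat_{b,t}(q)$. The result is a
smooth bundle over $B\times[0,1]$ with a family of definite pairs. These are tame
by Lemma~\ref{resolve}. At $t=0$ we recover the family of Step 2, and at $t=1$ the
pairs are holomorphic symplectic forms. The bundle is isomorphic to
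$X\times[0,1]$, by an isomorphism which is the identity at $t=0$.

Finally, the periods do not depend on $t$. The real second homology of a fiber is
spanned by the exceptional spheres and by cycles disjoint from them. The
integrals over the spheres vanish, and the other integrals are computed on $Y_b$,
where the class of the pair is constant. \done

\section{Teichm\"uller space of hypersymplectic structures}

We now pass from special periods to all periods. A {\bf box} is a subset
$U_1\times U_2\times U_3\subset\D$, with each $U_j\subset H^2(M,\R)$ open and convex.
Every point of $\D$ lies in a box. If one of the three classes is moved within a
box while the other two are fixed, it stays in the same chamber.

\begin{theorem}\label{serre}
The period map $\HS\to\D$ is a Serre fibration.
\end{theorem}

\pf It suffices to check this over a box. Let $\omega(s)$ be a continuous family of
triples parametrized by a disc, and $a(s,t)$ a homotopy of its periods inside the
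box. We replace the three forms one at a time.

By Lemma~\ref{chamber}, the class $a_1(s,t)$ lies in the taming cone of
$\omega_2(s)+i\omega_3(s)$, or in its opposite, whichever contains
$[\omega_1(s)]$. Lemma~\ref{select} gives forms $\eta_1(s,t)$ in this class such
that $(\eta_1(s,t),\omega_2(s),\omega_3(s))$ is hypersymplectic and
$\eta_1(s,0)=\omega_1(s)$. The same argument, applied to the pair formed by
$\eta_1(s,t)$ and $\omega_3(s)$, replaces $\omega_2(s)$ by a form $\eta_2(s,t)$ of
class $a_2(s,t)$. A third application gives $\eta_3(s,t)$. The triple
$(\eta_1,\eta_2,\eta_3)$ is the required lift. \done

\begin{theorem}\label{equiv}
The inclusions $\HK_a\subset\HS_a$ and $\HK\subset\HS$ are weak homotopy
equivalences.
\end{theorem}

\pfstep Call $a\in\D$ {\bf good} if every family of hypersymplectic triples with
periods $a$, on a bundle with structure group $\T$ over a closed manifold, can be
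deformed to a hyperk\"ahler family. We claim that this is equivalent to the
following property.
\begin{quote}
$(*)$ On any such bundle, every family of tame pairs with $[\Omega_b]=a_2+ia_3$
and $a_1\in\pm K(\Omega_b)$ can be deformed, through tame pairs, to an integrable
family.
\end{quote}
If $a$ is good, complete the pairs to triples by Lemma~\ref{select}, deform the
triples, and forget the first form. This proves $(*)$.

Conversely, assume $(*)$, and deform the last two forms of a given family of
triples to integrable pairs. By Lemma~\ref{chamber}, $a_1$ stays in $\pm K$ along
the way. At the end each fiber is a complex K3 surface or a complex torus. Its
K\"ahler cone is the intersection of $V$ with a chamber, and lies in $K$, so it
equals $K\cap V$. Thus the projection of $a_1$ to $V$ is a K\"ahler class, up to
sign. By Yau's theorem this class has a Ricci-flat representative, which depends
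smoothly on $b$. Adding a constant combination of $\omega_2$ and $\omega_3$, we get
a form of class $a_1$ completing the pair to a hyperk\"ahler triple.
Lemma~\ref{select}, with both ends prescribed, supplies the first form along the
whole deformation. So $a$ is good.

\step2 All periods are good. Indeed, $(*)$ depends on $a_1$ only through its
chamber. Goodness is invariant under $GL(3,\R)$, so the same is true for $a_2$ and
$a_3$. Therefore goodness is constant on every box. Since $\D/GL(3,\R)$ is
connected, it is enough to find one good point.

For a K3 surface this is Theorem~\ref{kummer}. For the torus, take the periods of
a flat hyperk\"ahler structure on $E\times E$, with $a_2+ia_3$ the class of the
holomorphic form, and apply Theorem~\ref{torus} with $F$ the class of a factor.

\step3 Fix $a\in\D$ and $\omega^0\in\HK_a$. Every component of $\HS_a$ meets
$\HK_a$. So it suffices to show that, for $k\geq1$, any map
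$f:(D^k,S^{k-1})\to(\HS_a,\HK_a)$ is homotopic, as a map of pairs, to a map into
$\HK_a$.

By Theorem~\ref{torelli}, on $S^{k-1}$ we have $f(s)=\varphi_s^*\omega^0$ for a
continuous map $\varphi:S^{k-1}\to\T$. The set $\HS_a$ is open in an affine
Fr\'echet space. After a homotopy of pairs, we may therefore assume that $\varphi$
and $f$ are smooth, and that $f$ is radially constant near the boundary. Use
$\varphi$ to glue the family $f$ on $D^k\times M$ to the constant family $\omega^0$
on a second copy of $D^k\times M$. We get a family of triples over
$S^k=D_+\cup D_-$ which equals $f$ over $D_+$ and is hyperk\"ahler over $D_-$.

By Step 2, this family can be deformed to a hyperk\"ahler one. By
Theorem~\ref{torelli}, the bundle has a continuous trivialization in which the
deformed family is the constant $\omega^0$. In this trivialization the original
family is a null-homotopic map $g:S^k\to\HS_a$. It sends $D_-$ into $\HK_a$, and on
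$D_+$ it has the form $g(s)=\psi_s^*f(s)$ for a map $\psi:D_+\to\T$.

Extend $g$ to the ball $D^{k+1}$, and extend $\psi$ by a retraction of this ball
onto $D_+$. The map $s\mapsto(\psi_s^{-1})^*g(s)$ equals $f$ on $D_+$ and sends $D_-$
into $\HK_a$. It gives the required homotopy.

\step4 The inclusion $\HK\subset\HS$ is a map of Serre fibrations over $\D$, by
Theorems \ref{torelli} and \ref{serre}. It is a weak equivalence on each fiber,
hence on the total spaces. \done

The orbit map $\T\to\HK_a$ is a homeomorphism, so this completes the proof of
Theorem~\ref{main}(b).

\begin{theorem}\label{teich}
The map $\HK/\Diff_0\to\Teich_{hs}$ is bijective. The period map
$\Teich_{hs}\to\D$ is a covering, trivial over each component of $\D$. In
particular, $\Teich_{hs}$ is Hausdorff.
\end{theorem}

\pf The fiber of $\Teich_{hs}$ over $a$ is $\pi_0(\HS_a)=\pi_0(\HK_a)$, and the
components of $\HK_a$ are its $\Diff_0$-orbits. This proves the first claim.

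Let $U$ be a box. As $U$ is contractible, Theorem~\ref{serre} shows that each
component of $\Per^{-1}(U)\subset\HS$ meets each $\HS_a$, $a\in U$, in exactly one
component. The components of $\Per^{-1}(U)$ are open. The map $\Per$ is open,
being the restriction of a surjective linear map to an open set. So each
component of $\Per^{-1}(U)$ defines an open subset of $\Teich_{hs}$ which maps
homeomorphically onto $U$. Hence $\Teich_{hs}\to\D$ is a covering.

Since $\D/GL(3,\R)$ is simply connected, any loop in $\D$ based at $a$ is homotopic
to a loop $g_ta$, where $g_t$ is a loop in $GL(3,\R)$ based at the identity. For
$\omega\in\HS_a$, it lifts to the closed loop $g_t\omega$. So the covering has no
monodromy. \done

We end by describing the hypersymplectic extensions of a single symplectic form.

\begin{corollary}\label{symp}
Let $\omega=(\omega_1,\omega_2,\omega_3)$ be a hyperk\"ahler triple on a K3
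surface, and $\mathcal E\subset\HS$ the space of all triples with first member
$\omega_1$. Then $\mathcal E\cap\HK\subset\mathcal E$ is a weak homotopy
equivalence. If $[\omega_1]$ is orthogonal to no root, then any symplectomorphism
of $\omega_1$ satisfying the assumptions of Corollary~\ref{positive} is
symplectically isotopic to the identity.
\end{corollary}

\pf Let $\D'\subset\D$ be the slice $a_1=[\omega_1]$. By Theorems \ref{serre} and
\ref{equiv}, the parts of $\HK$ and $\HS$ lying over $\D'$ are weakly equivalent.
Taking the first form maps both of them to the space of symplectic forms of class
$[\omega_1]$. These maps are $\Diff_0$-equivariant, so they are locally trivial by
Moser's theorem. Therefore their fibers over $\omega_1$ are weakly equivalent.

For $\varphi$ as in the second claim, the segment from $\omega$ to $\varphi^*\omega$
lies in $\mathcal E$. So these two triples are joined by a path in
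$\mathcal E\cap\HK$. Its periods form a loop in $\D'$. Since no root is orthogonal
to $[\omega_1]$, the space $\D'$ is homotopy equivalent to $GL(2,\R)$. After adding
to the path some full rotations of $(\omega_2,\omega_3)$, we may assume that the
loop is contractible. By Theorem~\ref{torelli} and Moser's theorem,
$\mathcal E\cap\HK$ is a principal bundle over $\D'$, whose group consists of the
symplectomorphisms of $\omega_1$ lying in $\T$. Hence $\varphi$ belongs to the
identity component of this group. \done

\end{document}
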